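\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\holo}{\mathcal{O}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}

\title{Proper Embeddings of Stein Manifolds in Every Codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Andrist and Kutzschebauch proved that an embedded bordered Riemann surface in an
affine surface with the algebraic overshear density property can be re-embedded
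properly. We prove a counterpart for Stein manifolds of every dimension and every
positive codimension, which needs neither a boundary nor an initial holomorphic
embedding. For a class of targets containing $\CC^n$ ($n\geq3$),
$\mathrm{SL}_m(\CC)$ and the manifolds $uv=p(z)$ of dimension at least three, the
only obstructions to a proper holomorphic embedding are topological.

In particular, a Stein manifold of dimension $d\geq2$ is a closed hypersurface of
$\CC^{d+1}$ if and only if it is parallelizable.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{History}
Forstneri\v c and Wold \cite{FW09} showed that if a compact bordered Riemann
surface embeds holomorphically in $\CC^2$, then its interior embeds properly.
Andrist and Kutzschebauch \cite[Theorem 5.1]{AK} replaced $\CC^2$ by any affine
surface with the algebraic overshear density property. Both proofs move the
boundary to infinity by automorphisms. They depend on the boundary being a real
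curve, whose hull is controlled by Stolzenberg's theorem \cite{St}.

For a Stein manifold $S$ of dimension $d\geq2$, the general results require a
large codimension. Eliashberg and Gromov \cite{EG} and Sch\"urmann \cite{Sc}
embedded $S$ properly in $\CC^n$ for $n=[3d/2]+1$. By examples of Forster
\cite{Fo70}, no smaller $n$ serves all $S$ at once. For $n>2d$ the target can be
any Stein manifold with the density property \cite{AFRW}, and any Stein manifold
at all if $S$ is a strongly pseudoconvex domain \cite{DF}.

Much less is available in codimension one. Forster \cite{Fo67} observed that a
smooth closed hypersurface of $\CC^{d+1}$ is parallelizable. Globevnik \cite{Gl}
realized certain small perturbations of the polydisc as such hypersurfaces.
Recently Du, Forstneri\v c and Xie \cite{DFX} proved that every parallelizable
Stein manifold immerses in $\CC^d$.

\subsection{The new results}
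Throughout, $X$ is a connected Stein manifold of dimension $n$ and $S$ is a Stein
manifold of dimension $d$, with $1\leq d<n$. The proof in \cite{AK} uses the
quotient map of a locally nilpotent derivation, a function with general fibre
$\CC$. Its role is taken here by the following condition.

\begin{itemize}
\item[(F)] $X$ has the density property, and there are $h\in\holo(X)$ and a disc
$\Delta\subset\CC$ such that $h^{-1}(\Delta)$ is biholomorphic over $\Delta$ to
$\Delta\times Z$, where $Z$ is a connected Stein manifold with the density
property and $\dim Z\geq2$.
\end{itemize}
Thus $n\geq3$. Examples are listed in Section \ref{sec-ex}.

\begin{theorem}\label{thm-main}
Let $f\colon S\to X$ be continuous, and let $\vartheta\colon TS\to f^*TX$ be an
injective homomorphism of complex vector bundles whose cokernel has a nowhere
vanishing section. Suppose that near a compact $\holo(S)$-convex set $R$, possibly
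empty, $f$ is a holomorphic embedding and $\vartheta=df$.
\begin{enumerate}
\item If $X$ satisfies {\rm(F)}, then $f$ is homotopic to a proper holomorphic
embedding $S\to X$, which can be taken arbitrarily close to $f$ on $R$.
\item For arbitrary $X$, the same holds after restricting $f$ to a suitable Runge
open set $\Omega\supset R$ of $S$, which depends on the approximation.
\end{enumerate}
\end{theorem}

In particular, under (F), an embedded Stein manifold with a nowhere vanishing
normal field can be re-embedded properly. This is the direct analogue of
\cite[Theorem 5.1]{AK}, since along an open Riemann surface such a field always
exists. Some hypothesis of this kind is needed, because the normal bundle of a
closed submanifold of $\CC^n$ has zero Euler class. The exact condition is the
following.

\begin{theorem}\label{thm-oka}
Let $X$ satisfy {\rm(F)}. A continuous map $S\to X$ is homotopic to a proper
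holomorphic embedding if and only if it is homotopic to a proper smooth embedding
$g$ whose normal bundle has a complex structure $N$ with $TS\oplus N\cong g^*TX$.
\end{theorem}

\begin{corollary}\label{cor}\hfill
\begin{enumerate}
\item A Stein manifold of dimension $d\geq2$ admits a proper holomorphic embedding
into $\CC^{d+1}$ if and only if its complex tangent bundle is trivial. This applies
to every pseudoconvex domain in $\CC^d$.
\item If $X$ satisfies {\rm(F)} and $n\geq[3d/2]+1$, then every continuous map
$S\to X$ is homotopic to a proper holomorphic embedding.
\end{enumerate}
\end{corollary}

We do not know whether (F) can be replaced by the density property alone when
$n\geq3$. For $n=2$ only Theorem \ref{thm-main}(2) applies. It changes the
bordered surface slightly, so it does not contain \cite[Theorem 5.1]{AK}, and the
embedding problem for open Riemann surfaces in $\CC^2$ is not settled here.

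The method is to construct the \emph{inverse} of the embedding, as a continuous map
on a compact part of $X$ which is holomorphic near the preimage of $S$. We
alternately enlarge this compact set and the part of $S$ that is covered. Section
\ref{sec-def} sets this up. Section \ref{sec-lem} contains the main new tool,
Lemma \ref{lem-fold}, and a lemma on hulls. The theorems are proved in Section
\ref{sec-emb}.

\section{Definitions}\label{sec-def}

A compact subset of a Stein manifold $Y$ is called \emph{$\holo$-convex} if it is
$\holo(Y)$-convex. The word \emph{convex} alone has its affine meaning. ``Near
$A$'' means on an open neighbourhood of $A$. A \emph{bundle map} is a continuous
map of complex vector bundles which is a linear isomorphism on each fibre. We write
psh for plurisubharmonic, and $x_1=\re z_1$.

We use the following known results.

\smallskip\noindent
\textbf{(T1) Hulls.} Every $\holo$-convex set $L$ is the zero set of a continuous
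psh function $\rho\geq0$ on $Y$. Hulls are upper semicontinuous. If $u$ is psh near
the hull $\widehat Q$, then $\max_{\widehat Q}u=\max_Qu$. Consequently, if $V$ is a
closed analytic subset of a neighbourhood of $\widehat Q$ and $Q\subset L\cup V$,
then $\widehat Q\subset L\cup V$: use $\rho+\varepsilon\log\sum|w_i|^2$, where the
$w_i$ define $V$. The union of $L$ with a smooth arc disjoint from it is
$\holo$-convex \cite{St}.

\smallskip\noindent
\textbf{(T2) Complements} (Morse theory, cf.\ \cite{F94}). If $Q$ is
$\holo$-convex, then $(Y,Y\setminus Q)$ is $(\dim Y-1)$-connected. So is
$(Y\setminus Q,Y\setminus Y_0)$, if $Y_0$ is a regular sublevel set of a strongly
psh exhaustion and $Q\subset Y_0^\circ$.

\smallskip\noindent
\textbf{(T3) Splitting} \cite[Theorem 4.1]{F03}. Let $A$, $B$, $A\cap B$, $A\cup B$
be Stein compacts with
$\overline{A\setminus B}\cap\overline{B\setminus A}=\emptyset$. Every holomorphic
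map $\gamma$ close to $\id$ on a fixed neighbourhood of $A\cap B$ satisfies
$\gamma\alpha=\beta$ on a smaller fixed neighbourhood. Here $\alpha$ and $\beta$
are injective and holomorphic on fixed neighbourhoods of $A$ and $B$, and they tend
to $\id$ as $\gamma$ does.

\smallskip\noindent
\textbf{(T4) Anders\'en--Lempert theory} \cite{AL,FRo,V,KR}. Let $Z$ be Stein with
the density property, and $\Delta$ a disc or a point. Let $\phi_t$ be an isotopy of
fibre-preserving injective holomorphic maps near a compact set
$Q\subset\Delta\times Z$, with $\phi_0=\id$ and all $\phi_t(Q)$ $\holo$-convex.
Then near $Q$ the map $\phi_1$ is a uniform limit of fibre-preserving automorphisms.

\smallskip\noindent
\textbf{(T5) Totally real manifolds.} Let $M$ be a compact real manifold with
$\dim M<\dim_\CC Y$. Let $g\colon M\to Y$ be covered by a fibrewise injective
complex linear map $TM\otimes\CC\to TY$. Suppose that near a closed set $g$ is an
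embedding and this map is $dg$. Then the pair is homotopic, relative to that set
and with a $C^0$-small change of $g$, to a totally real embedding and its
differential (\cite{Gr} and general position).

Next let $Q$ and $Q\cup M$ be $\holo$-convex, with $M$ totally real. A smooth map
to a complex manifold which is holomorphic near $Q$ and $\bar\partial$-flat along
$M$ can be approximated on $Q\cup M$, with its jets of any finite order, by maps
holomorphic near $Q\cup M$ \cite[Section 3.8]{F17}.

\begin{definition}
Let $L\subset L'$ be $\holo$-convex.
\begin{enumerate}
\item $L'$ arises from $L$ by attaching a \emph{cap} $B$ if there is a chart $z$ on
an open set $\mathcal U$ such that $B=L'\cap\mathcal U\cap\{x_1\geq-3\}$ is compact,
$\holo$-convex, convex in the chart and meets $\{x_1=-3\}$, and
$L=L'\setminus(B\cap\{x_1>0\})$.
\item $L'=L\cup E$ arises by attaching a \emph{handle} $E$ if $L=\{\sigma\leq c\}$
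is a regular sublevel set of a strongly psh exhaustion, $E$ is a totally real disc
attached transversally along $E\cap L=\partial E$, and $\{\sigma\leq c'\}\cup E$ is
$\holo$-convex for all $c'\geq c$ near $c$.
\end{enumerate}
\end{definition}

In (1), pushing towards a point of $B\cap\{x_1=-3\}$ deforms $L'$ within itself
into $L'\setminus(B\cap\{x_1>-2\})$, and the deformation is stationary off $B$. We
call this \emph{collapsing the cap}.

\begin{lemma}\label{lem-exh}
Let $\mathcal P$ be a family of $\holo$-convex sets containing a given member
$L_0$. Suppose that every member has a neighbourhood in which all $\holo$-convex
sets containing $L_0$ are members. Suppose also that $\mathcal P$ is closed under
attaching caps and handles disjoint from $L_0$. Then $\mathcal P$ contains every
$\holo$-convex set $L\supset L_0$.
\end{lemma}

\begin{proof}
The usual bump method \cite[Sections 3.11, 5.10, 5.11]{F17} exhausts $Y$, starting
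from a small neighbourhood of $L_0$, by three operations: attaching handles,
passing to subsets of small neighbourhoods, and attaching convex bumps. In a convex
bump $A\subset A'$ both sets are $\holo$-convex, their intersections with a small
Runge coordinate ball $\mathcal U$ are convex and non-empty, and
$\overline{A'\setminus A}\subset\mathcal U$. For $p\in A'\setminus A$ there is an
affine coordinate $z_1$ with $x_1(p)>0$ and $x_1<-3$ on $A\cap\mathcal U$. Removing
finitely many such sets $\{x_1>0\}$ in turn brings $A'$ into any given
neighbourhood of $A$. The intermediate sets are $\holo$-convex by (T1), applied to
$\max(x_1,0)$ extended by zero. Read backwards, each step attaches a cap.
\end{proof}

\begin{definition}
A \emph{formal embedding} of $S$ in $X$ consists of a holomorphic vector bundle
$N\to S$ of rank $n-d$, a Hausdorff space $W$ containing $N$ as an open subset and
the zero section $S$ as a closed subset, a homotopy equivalence $q\colon W\to X$,
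and a bundle map $\iota\colon TN\to TX$ covering $q|_N$.
\end{definition}

\begin{definition}
A \emph{realization} of a formal embedding over an $\holo$-convex set $L\subset X$
consists of a continuous map $G\colon U\to W$ on an open set $U\supset L$, and a
homotopy $H$ of bundle maps $TU\to TX$ from the inclusion to a bundle map $\Gamma$
covering $q\circ G$. With $\Sigma=G^{-1}(S)$, we require:
\begin{itemize}
\item[(R1)] near $\Sigma$, the map $G$ is an injective holomorphic map to $N$, and
$\Gamma=\iota\circ dG$;
\item[(R2)] $K=G(L\cap\Sigma)$ is $\holo$-convex in $S$.
\end{itemize}
The \emph{associated embedding} is $(G|_\Sigma)^{-1}$. Approximation \emph{over
$L$} refers to the compact-open topologies for the restrictions of $G$ and $H$
to $L$.
\end{definition}

We may shrink $U$, so injectivity need only be checked on $L\cap\Sigma$. After a
small perturbation of $G$ and $dG$, we restore the conditions on $\Gamma$ by
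appending a short homotopy to $H$, without further mention.

\begin{remark}\label{rem-hull}
Condition (R2) holds as soon as $\widehat K\subset G(\Sigma)$. Indeed, let $f$ be
the associated embedding. The Oka--Weil theorem on $\widehat K$, applied to
$u\circ f$ with $u\in\holo(X)$, gives $f(\widehat K)\subset L$. Hence a realization
over $L$ is also one over every $\holo$-convex subset of a small neighbourhood
of $L$.
\end{remark}

\section{A folding lemma and holomorphic convexity}\label{sec-lem}

The first lemma folds a large convex set into a neighbourhood of a small one, by a
map which agrees with an automorphism wherever it meets a given subvariety. Flows
whose time is a high power of a function are familiar from \cite{Gl}, and shears
are used to control properness in \cite{BF,FW09,AK}. Treating a boundary circle arc
by arc is in the spirit of \cite{AF}.

\begin{lemma}\label{lem-fold}
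Let $C\subset B\subset\CC^n$ be non-empty compact convex sets, $U\supset C$ a
convex open set, and $V\subsetneq U$ a closed analytic subset. There are an
automorphism $\Psi$ of $\CC^n$, arbitrarily close to $\id$ on $C$, and a continuous
map $\kappa$ from a neighbourhood of $B$ to $U$, such that
\[
\kappa=\Psi\quad\text{near }C\cup\kappa^{-1}(V).
\]
If $C=B\cap\{z_1\in\overline\Delta\}$ for a disc $\Delta$, then $\Psi$ can be
chosen to preserve $z_1$ and to be close to $\id$ on any given compact subset of
$\overline\Delta\times\CC^{n-1}$.
\end{lemma}

\begin{proof}
We call the last assertion the special case, and argue by induction on $n$.

\emph{Step 1: the special case implies the general one.} Solutions can be composed.
Let $(\Psi_1,\kappa_1)$ be a solution for $(C,B,U,V)$, with $\kappa_1$ defined on a
convex open set $U_1$. Then $V_1=\kappa_1^{-1}(V)$ is a closed nowhere dense
analytic subset of $U_1$. If $(\Psi_2,\kappa_2)$ is a solution for
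$(B,B_2,U_1,V_1)$ with $\Psi_2$ close enough to $\id$, then
$(\Psi_1\Psi_2,\kappa_1\kappa_2)$ is a solution for $(C,B_2,U,V)$.

Now $C$ is an intersection of cylinders $\{\ell\in\overline\Delta\}$ with $\ell$
linear. Finitely many of them cut $B$ down to a subset of $U$. We remove these cuts
one at a time by the special case.

\emph{Step 2: flows.} The lemma in a given dimension has the following consequence.
For every compact convex $D\subset U$ there are a holomorphic flow $\varphi_t$,
$t\in\CC$, and a continuous map $r$ to $U$, defined near
$\bigcup_{|t|\leq1}\varphi_t(D)$, such that
\begin{equation}\label{eq-flow}
r=\id\text{ near }D\cup r^{-1}(V),\qquad
r\varphi_t(D)\cap V=\emptyset\text{ for }|t|=1.
\end{equation}
Indeed, take a compact convex neighbourhood $C\subset U$ of $D$, and $a$ with
$C\subset a\DD^n$. Take a solution for $B=a\overline\DD{}^n$ with
$U_1\subset2a\DD^n$. Compose it with a solution of the special case for
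$B_2=4a\overline\DD\times a\overline\DD{}^{n-1}$. Since $\Psi_2$ preserves $z_1$,
the composite $(\Psi,\kappa)$ satisfies $\kappa^{-1}(V)\subset\{|z_1|<2a\}$. We may
assume $\Psi^{-1}(D)\subset C$. Put $r=\kappa\Psi^{-1}$ and
$\varphi_t(z)=\Psi(\Psi^{-1}(z)+3at\,e_1)$.

\emph{Step 3: the special case.} Write points as $(c,w)\in\CC\times\CC^{n-1}$, and
denote slices by $U_c,V_c,\dots$. Only countably many non-empty slices $U_c$ lie in
$V$. Replace $B$ by a small convex neighbourhood, and choose a slightly larger disc
concentric with $\Delta$, which we normalize to be $\DD$. We can arrange that
$P=B\cap\{|c|\leq1\}\subset U$ and that no non-empty $U_c$ with $|c|=1$ lies in $V$.

It suffices to construct $\Psi$, and $\kappa$ on $P$, so that $\kappa$ omits $V$ on
$P\cap\{|c|=1\}$. For the radial retraction $B\to P$ from a point of $C$ sends
$B\setminus P$ to this set, and so extends $\kappa$. If $n=1$, take
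$\Psi=\kappa=\id$.

Let $n>1$. For $|c|=1$ and $P_c\neq\emptyset$, apply Step 2 in dimension $n-1$ to
$U_c$, $V_c$ and a neighbourhood $D$ of $P_c$. After restricting $r$ to a compact
neighbourhood of $\bigcup\varphi_t(D)$, the same data work for all nearby $c$.
Hence we can divide the circle into arcs $I_j=[c_j,c_{j+1}]$, $j\in\mathbb Z/m$,
with small neighbourhoods $O_j\subset\CC$ and data $(D_j,\varphi^j,r_j)$, as
follows. For $c\in\overline O_j$ we have $P_c\subset D_j^\circ$, the map $r_j$ takes
values in $U_c$, and \eqref{eq-flow} holds with $V_c$. Arcs and division points over
which $P$ is empty are ignored.

Choose $b_j\in(D_{j-1}\cap D_j)^\circ\setminus V_{c_j}$. For $i=j,j+1$, the set of
$t\in\overline\DD$ with $r_j\varphi^j_t(b_i)\in V_{c_i}$ is a compact analytic
subset of $\DD\setminus\{0\}$ by \eqref{eq-flow}. So it is finite, and after
rotating the time of $\varphi^j$ we have
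\begin{equation}\label{eq-ray}
r_j\varphi^j_t(b_i)\notin V_{c_i}\qquad(0\leq t\leq1,\ i=j,j+1).
\end{equation}

We next shrink the slices near the division points. Choose zero-free functions
$a_j$ in the disc algebra with values close to $[0,1]$, such that $a_j(c_j)$ is
close to $0$ and $a_j$ is close to $1$ outside a small neighbourhood of $c_j$. (Map
$\DD$ conformally onto a thin ellipse with major axis $[\varepsilon,1]$, and
precompose with a suitable automorphism of $\DD$.) Let $\sigma_c$ be the
composition of the maps $w\mapsto b_j+a_j(c)(w-b_j)$. By convexity,
$\sigma_c(P_c)\subset U_c$ for $|c|\leq1$, and $\sigma_c(P_c)\subset D_j^\circ$ if
also $c\in\overline O_j$. By \eqref{eq-ray}, there are closed arcs $J_j$ interior to
$I_j$ such that
\begin{equation}\label{eq-ends}
r_j\varphi^j_t\sigma_c(P_c)\cap V_c=\emptyset
\qquad(0\leq t\leq1,\ c\in\overline{I_j\setminus J_j}).
\end{equation}
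Choose neighbourhoods $O_j'\Subset O_j$ of $J_j$ whose closures are disjoint, miss
$\overline\Delta$, and meet the circle only in $I_j$.

Let $\tau_j$ map $\DD$ conformally onto $\DD\setminus[0,1)$, so that its continuous
extension sends $J_j$ to the unit circle and the complementary arc to the slit.
For large $\nu$ put
\[
\Psi_c=\varphi^1_{\tau_1(c)^\nu}\circ\dots\circ\varphi^m_{\tau_m(c)^\nu}\circ\sigma_c,
\qquad \Psi(c,w)=(c,\Psi_c(w)).
\]
On $P$ define $\kappa(c,w)=(c,r_j\Psi_c(w))$ if $c\in O_j'$, and $\kappa=\Psi$
elsewhere.

The powers $\tau_j^\nu$ tend to $0$ uniformly on $\overline\DD\setminus O_j'$.
Therefore, on $P_c$, the map $\Psi_c$ is uniformly close to
$\varphi^j_{\tau_j(c)^\nu}\sigma_c$ for $c\in O'_j$, and to $\sigma_c$ for all other
$c$. In particular $\Psi_c(P_c)\subset D_j^\circ$ for $c\in\partial O_j'$. Thus
$\kappa$ is well defined and continuous, takes values in $U$, and equals $\Psi$
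near $C\cup\kappa^{-1}(V)$. It omits $V$ over $J_j$ by \eqref{eq-flow}, and over the
rest of the circle by \eqref{eq-ends}.

These properties persist when $\tau_j^\nu$ and $\log a_j$ are replaced by
polynomials approximating them on $\overline\DD$. Then $\Psi$ is an automorphism of
$\CC^n$. It is close to $\id$ on the given compact set, because $a_j$ is close to
$1$ and $\tau_j^\nu$ is close to $0$ on $\overline\Delta$.
\end{proof}

The second lemma restores holomorphic convexity in positive codimension, a question
discussed in \cite{FRi}. It is close to the approximation by embeddings with
complete pluripolar image of Demailly, Lempert and Shiffman \cite[Section 4]{DLS}.
We give a direct proof of the form we need.

\begin{lemma}\label{lem-convex}
Let $Y$ and $X$ be Stein manifolds with $\dim Y<\dim X$. Let $A\subset Y$ and
$L\subset X$ be $\holo$-convex, and let $f$ be a holomorphic map to $X$ defined
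near $A$.
\begin{enumerate}
\item For every open $O\supset L\cup f(A)$, the map $f$ is a uniform limit near $A$
of holomorphic maps $f'$ such that the hull of $L\cup f'(A)$ lies in $O$.
\item If $f$ is an embedding and $f(\partial A)\cap L=\emptyset$, then
$L\cup f'(A)$ can be made $\holo$-convex.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We first reduce to a Euclidean target. Embed $X$ in some $\CC^k$, and let $\nu$
be a holomorphic complement of $TX$. The map $(y,v)\mapsto f(y)+v$ on $f^*\nu$ is
transverse to $X$ along $v=0$, and its source has dimension less than $k$. Apply
the Euclidean case to a small neighbourhood of $A$ in $f^*\nu$. The preimage of $X$
under the perturbed map is the graph of a small holomorphic section, and
restriction to it gives $f'$.

So let $X=\CC^n$. Adding trivial factors, we may assume $\dim Y=n-1$. Enlarge $A$
slightly, so that approximation on $A$ suffices. By Stout's theorem
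\cite[Theorem 1.6]{DLS}, a relatively compact Runge open set of a Stein manifold is
biholomorphic to a Runge open set of an affine algebraic manifold. We may therefore
assume that $Y$ is affine algebraic, and that $f$ is polynomial and has rank $n-1$
at some point of $A$ in each component of $Y$.

Choose polynomials $h_1,\dots,h_l$ with $|h_i|\leq1/e$ on $A$ such that
$A^+=\{\max|h_i|\leq1\}$ is a compact subset of $f^{-1}(O)$. Let $\mathbb B$ be a
large closed ball about $0$, and $T=\mathbb B\setminus O$. For a large integer $m$
put
\[
\varepsilon=e^{-m},\qquad m_1=m,\qquad D_j=m_j^{n+1},\qquad m_{j+1}=m^3D_j,
\]
\[
f_0=f,\qquad f_j=f_{j-1}+\sum_{i=1}^l h_i^{m_j}\xi_{ji}\qquad(1\leq j\leq n+1).
\]
Here the $\xi_j=(\xi_{ji})_i\in(\CC^n)^l$ are independent and uniformly distributed
in a fixed ball. We take it so small that all $f_j(A^+)$ keep a fixed positive
distance from $T$. Constants below do not depend on $m$. Note that $f_j\to f$ near
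$A$ as $m\to\infty$.

Fix $x\in T$ and $\xi_1,\dots,\xi_{j-1}$. The pairs $(y,\xi_j)$ with
$(h_i(y))_i\neq0$ and $f_j(y)=x$ form a variety of dimension $nl-1$. By B\'ezout's
inequality, its projection lies in a hypersurface $\Xi\subset\CC^{nl}$ of degree at
most $D_j$. If $|f_j(y)-x|\leq2\varepsilon$, then $y\notin A^+$, so some
$|h_i(y)|>1$. Changing $\xi_{ji}$ shows that $\dist(\xi_j,\Xi)\leq2\varepsilon$. In
a fixed ball, the $2\varepsilon$-neighbourhood of $\Xi$ has volume
$O(D_j\varepsilon^2)$, by the upper and lower area bounds for complex hypersurfaces.

Each $D_j$ is a power of $m$. So the probability that $x$ is within $2\varepsilon$
of all $n+1$ sets $f_j(Y)$ is at most $m^{O(1)}\varepsilon^{2n+2}$. Since $T$ has
an $\varepsilon$-net with $O(\varepsilon^{-2n})$ points, we can choose the $\xi_j$
so that every $x\in T$ has distance at least $\varepsilon$ from some $f_j(Y)$.

Put $f'=f_{n+1}$, and fix such $x$ and $j$. The closure of $f_j(Y)$ is the zero set
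of a polynomial $p$ of degree at most $D_j$, which we normalize by
$\max_{2\mathbb B}|p|=1$. Factoring $p$ on the lines through $x$ gives
$\log|p(x)|\geq-D_j(m+O(1))$. On $A$ we have $|f'-f_j|=O(e^{-m_{j+1}})$, hence
$\log|p|\leq-m_{j+1}+O(1)$ on $f'(A)$. Let $\rho\geq0$ be psh with zero set $L$. For
large $m$, the psh function
\[
\rho+\frac{\log|p|}{m^2D_j}
\]
is non-positive on $L\cup f'(A)$. At $x$ it is at least $\min_T\rho-O(1/m)>0$. So
the hull, which lies in $\mathbb B$, misses $T$.

(2) Choose small $\holo$-convex neighbourhoods $A\Subset A_1\Subset A_2$ with
$f(A_2\setminus A^\circ)\cap L=\emptyset$. Let $\pi$ be a holomorphic left inverse
of $f$ near $f(A_2)$, and let $\rho\geq0$ be psh on $Y$ with zero set $A_1$. Then
$\rho\circ\pi$, extended by zero near $L$, is psh on a neighbourhood $O$ of
$L\cup f(A_2)$. Apply (1) to $A_2$ and $O$. By (T1), the hull of $L\cup f'(A)$ lies
in the zero set of this function, so it misses $f'(\partial A_2)$. By (T1) again,
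it lies in $L\cup f'(A_2)$. Repeating the argument with $f'$ for $f$ and $A$ for
$A_1$ shows that it equals $L\cup f'(A)$.
\end{proof}

\section{Condition (F) -- examples}\label{sec-ex}

The following manifolds satisfy (F). For the density property of the affine ones,
see \cite[Section 4]{AK} and the references there. The first three have the
algebraic overshear density property.
\begin{enumerate}
\item $\CC^n$ for $n\geq3$, with $h=z_1$.
\item The smooth hypersurfaces $\{uv=p(z)\}\subset\CC^2\times\CC^m$ for $m\geq2$ and
$p$ non-constant. Take $h=u$, which is a trivial fibration over $\CC^*$ with fibre
$\CC^m$.
\item $\mathrm{SL}_m(\CC)$ for $m\geq2$. The upper left entry is a trivial fibration
over $\CC^*$ with fibre $\CC^{2m-2}\times\mathrm{SL}_{m-1}(\CC)$.
\item $\CC\times Z$ for every connected Stein manifold $Z$ with the density
property and $\dim Z\geq2$, see \cite{V}. In particular, $Z$ can be any affine
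surface with the algebraic overshear density property.
\item The Koras--Russell cubic $\{x+x^2y+u^2+v^3=0\}$, with $h=x$.
\end{enumerate}

\section{Embedding Stein manifolds}\label{sec-emb}

Fix a formal embedding of $S$ in $X$. The first proposition holds for every Stein
manifold $X$.

\begin{proposition}\label{prop-target}
Let $L_0\subset L^*$ be $\holo$-convex in $X$. Every realization over $L_0$ can be
approximated over $L_0$ by realizations over $L^*$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem-exh} to the family of sets over which there is a realization
in a prescribed open neighbourhood of the given one. By Remark \ref{rem-hull}, it
remains to pass from a realization $(G,H)$ over $L$ to one over $L'$, with
approximation over $L_0$, when $L'$ arises by attaching a cap or a handle.

\medskip\noindent
\emph{Case 1: a cap $B$.} Put $C=B\cap L$ and $A=L'\setminus(B\cap\{x_1>-1\})$. We
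make the following choices in order.
\begin{itemize}
\item A neighbourhood $\widetilde C\Subset\mathcal U\cap\{x_1<0\}$ of $A\cap B$. This
fixes the neighbourhoods in (T3). Inside the one of $B$, fix a smaller compact
convex neighbourhood $B''$ of $B$.
\item An $\holo$-convex neighbourhood $L_1$ of $L$, small compared with these, over
which $G$ is a realization.
\item A small convex open set $U_1$ with $C\subset U_1\Subset L_1^\circ\cap\mathcal U$.
\item A compact convex neighbourhood $B^+$ of $B$, and a large disc
$\Delta\Supset z_1(C\cup\widetilde C)$, such that
$B^+\cap\{z_1\in\overline\Delta\}\subset U_1$.
\end{itemize}
Apply the special case of Lemma \ref{lem-fold} to $B^+$, $U_1$ and
$V=\Sigma\cap U_1$, with $\Psi$ very close to $\id$ on $\widetilde C$ as well. By
(T3), $\Psi\beta=\alpha$ near $A\cap B$, with $\alpha$ defined near $A$ and $\beta$
near $B$. Define a continuous map $\chi$ near $L'$ by
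\[
\chi=\alpha\text{ near }A,\qquad \chi=\kappa\beta\text{ near }B.
\]
It is close to $\id$ on $L$, and $\chi(L')\subset L_1$. Put $G'=G\chi$ and
$\Sigma'=\chi^{-1}(\Sigma)$.

Near $\Sigma'$ the map $\chi$ equals $\alpha$ or $\Psi\beta$. So it is locally
biholomorphic there, and injective on each of $A\cap\Sigma'$ and $B\cap\Sigma'$.
Since $\Psi$ preserves $z_1$, the image of $(B\setminus A)\cap\Sigma'$ lies in
$U_1\cap\{x_1>-2\}$, which misses $\alpha(A\setminus B)$. Hence $\chi$ is injective
on $L'\cap\Sigma'$.

Cover $\chi$ by the bundle map $\Lambda$ which is $d\alpha$ near $A$ and is given
near $B$ by the Jacobian matrix of $\Psi\beta$. Collapsing the cap gives a homotopy
from the inclusion to $\Lambda$ which is short over $L_0$. Followed by
$H\circ\Lambda$, it gives the required homotopy. Thus (R1) holds.

To prove (R2), let $\rho\geq0$ be psh with zero set $L'$. Taking the maximum with a
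large multiple of $\dist(\cdot,B'')$, we extend $\rho\beta^{-1}$ from $B''$ to a psh
function $\tilde\rho\geq0$ on $\CC^n$. Define $\rho'$ near $L_1$ to be
$\tilde\rho\,\Psi^{-1}$ on the part near $C$ where $x_1\geq-2$, and
$\rho\alpha^{-1}$ on the rest. The two formulas agree near the dividing slice, by
the choice of $L_1$. So $\rho'$ is psh, and $Q=L_1\cap\Sigma\cap\{\rho'=0\}$ is
$\holo$-convex.

Near each point of $L'\cap\Sigma'$ the map $\chi$ is biholomorphic and
$\rho'\chi=\rho$. Therefore $\chi(L'\cap\Sigma')$ is open and closed in $Q$, and so
it is $\holo$-convex. By Remark \ref{rem-hull}, its image under $G$ is
$\holo$-convex. This is (R2).

\medskip\noindent
\emph{Case 2: a handle $E$.} Precomposing $G$ with a generic biholomorphism close
to $\id$, we make $\partial E$ transverse to $\Sigma$. Choose sublevel sets
$L\Subset L_1\Subset L_2\Subset L_3$ so close to $L$ that $G$ is a realization over
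$L_3$ and $E\cap L_3$ is transverse to $\Sigma$. Put $K_i=G(L_i\cap\Sigma)$, and let
$f$ be the associated embedding, defined near $K_3$.

\emph{A smooth extension.} Since $q$ is a homotopy equivalence, $G$ and $H$ extend
continuously from a neighbourhood of $L_3$ to one of $L_3\cup E$. We now deform
$(G,\Gamma)$ away from $L_3$, appending each deformation to $H$ there.

First make $G|_E$ smooth near the preimage of $S$ and transverse to $S$. Then
$M=E\cap G^{-1}(S)$ is a compact manifold with $\partial M\subset\partial E$ and
\[
\dim M\leq n-2(n-d)<d.
\]
Any homotopy of $G|_M$ in $S$ extends to a homotopy of $G$ which keeps $M$ and the
transversality: lift it to $N$ on a tubular neighbourhood of $M$, and cut it off. So
by (T2) we can arrange that $G(M\setminus L_3)\cap K_3=\emptyset$.

Along $M$, write $\Gamma=\iota\lambda$ with $\lambda\colon TX|_M\to TS\oplus N$. As
$E$ is totally real, the $N$-component of $dG$ on $TE|_M$ extends to a complex
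linear surjection $TX|_M\to N$ which agrees with that of $\lambda$ near $L_3$. The
surjections $\CC^n\to\CC^{n-d}$ form a $2d$-connected space, over which
$\mathrm{GL}_n(\CC)$ fibres. We can thus deform $\lambda$ until its $N$-component is
this surjection. Then $\lambda$ injects $TM\otimes\CC$ into $TS$.

By (T5) we can make $G|_M$ a totally real embedding with $dG=\lambda$ on $TM$.
Lifting the homotopy to isomorphisms between the fibres of $TS$, we keep the
$N$-components equal. On $TE|_M$, the difference $\lambda-dG$ now vanishes on $TM$
and takes values in $TS$. We remove it by changing $G$ near $M$ in the directions of
$S$. Finally we change $G$ off $E$, so that it is $\bar\partial$-flat along $E$ near
$M$ and $dG=\lambda$ on $TX|_M$.

\emph{Control of the hull.} Put $M_1=G(M)$. Choose a smooth $\psi\colon S\to[0,1]$
with support in $K_1^\circ$, equal to $1$ on a compact neighbourhood $K^+$ of $K$. We
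claim that $K_2\cup M_1$ has a neighbourhood $O$ with the following property.
\begin{itemize}
\item[$(*)$] Let $\widetilde K$ be a compact set in a sufficiently small
neighbourhood of $K$, and let $\widetilde M$ be sufficiently $C^3$-close to $M_1$. If
the hull of $\widetilde K\cup\widetilde M$ lies in $O$, then it lies in
$\supp\psi\cup\widetilde M$.
\end{itemize}
For a small fixed $c>0$, the function $u=\dist(\cdot,\widetilde M)^2-c\psi$ is psh on
a fixed neighbourhood of $\overline{M_1\setminus K^+}$. Choose a neighbourhood $O_0$
of $K\cup M_1$ so thin that $\overline{O_0\setminus K^+}$ lies in it and $u<0$ on
$O_0\cap\partial K^+$. Then $\max(u,0)$, replaced by $0$ on $K^+$, is psh on $O_0$. By
(T1), this proves $(*)$ with $O_0$ in place of $O$.

Next let $\rho\geq0$ be psh on $X$ with zero set $L\cup E$. On $K_3$, the function
$\rho f$ vanishes exactly on $K\cup(M_1\cap K_3)$. Choose $\eta>0$ with
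$K_3\cap\{\rho f\leq\eta\}\subset O_0$. Choose $O$ so thin that
$O\setminus K_3^\circ\subset O_0$ and $\rho f<\eta$ on $O\cap\partial K_3$. Then
$\max(\rho f,\eta)$, extended by $\eta$ off $K_3$, is psh on $O$. So a hull as in
$(*)$ which lies in $O$ lies in $O_0$. The claim follows.

Approximate $G|_M$ by a real analytic map, and extend it to a Stein
complexification of $M$ in which $M$ is $\holo$-convex. Since $\dim M<d$, Lemma
\ref{lem-convex}(1) gives a $C^3$-close map $g$ such that the hull of $K_2\cup g(M)$
lies in $O$. We replace $G|_M$ by a map which equals $G$ near $L_1$ and $g$ outside
$L_2$, interpolating in $L_2^\circ\setminus L_1$, and we repeat the last two
adjustments of the smooth extension. Now the hull of $K_2\cup G(M)$ lies in $O$, and
$G$ is unchanged near $L_1$.

\emph{Approximation.} Let $Q_0$ be a small $\holo$-convex neighbourhood of
$L_1\cap\Sigma$ in $L_1$. Let $M_0$ be a small compact neighbourhood of $M$ in $E$ with
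$M_0\cap L_1\subset Q_0$. The set $Q_0\cup M_0$ is $\holo$-convex, because continuous
functions on $L_1\cup E$ which are holomorphic near $L_1$ are uniform limits of
functions in $\holo(X)$. By (T5), approximate $G$ on it by a holomorphic map, with
jets of order three. Patch this map with $G$ by a cut-off function which equals $1$
near $(L_1\cap\Sigma)\cup M$.

The resulting map $G'$ extends continuously to a neighbourhood of $L_1\cup E$ and
satisfies (R1). By transversality, $G'(L'\cap\Sigma')$ has the form
$\widetilde K\cup\widetilde M$ considered in $(*)$. Its hull lies in $O$ by
semicontinuity, hence in $\supp\psi\cup\widetilde M\subset G'(\Sigma')$. Remark
\ref{rem-hull} gives (R2).
\end{proof}

Condition (F) enters only in the next proposition. Separating compact sets by
automorphisms goes back, in this context, to \cite{FRi,AFRW}, and the fibrewise
version to \cite{Ku,FW20}.

\begin{proposition}\label{prop-source}
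Let $X$ satisfy {\rm(F)}, and let $K^*\subset S$ be compact. Every realization over
$L$ can be approximated over $L$ by realizations $G'$ over sets $L'\supset L$ with
$K^*\subset G'(L')$.
\end{proposition}

\begin{proof}
Choose an $\holo$-convex neighbourhood $A_0\subset G(\Sigma)$ of $K$, and put
$F_0=G^{-1}$ near $A_0$ in $N$. Then $H\circ dF_0$ is a homotopy from $dF_0$ to
$\iota$. Given $\varepsilon>0$, let $\mathcal P$ consist of the $\holo$-convex sets
$A\supset A_0$ of $S$ for which there exist
\begin{itemize}
\item an injective holomorphic map $F$ from a neighbourhood of $A$ in $N$ to $X$,
with $F(A\setminus A_0^\circ)\cap L=\emptyset$, and
\item a homotopy from $dF$ to $\iota$ near $A$ whose distance from $H\circ dF_0$ over
$A_0$ is less than $\varepsilon$.
\end{itemize}
By Lemma \ref{lem-convex}(2) we may always assume that $Q=L\cup F(A)$ is
$\holo$-convex. Here we use that a small perturbation of $F|_S$ extends to a small
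perturbation of $F$ on a Stein neighbourhood.

Suppose that some $A\in\mathcal P$ contains $K^*$. For small $\varepsilon$, there is
a diffeomorphism $\theta$ of $X$, $C^1$-close to $\id$, which equals $F_0F^{-1}$ near
the image under $F$ of a fixed neighbourhood of $K$ in $S$. Put $G'=G\theta$ near $L$
and $G'=F^{-1}$ near $F(A)$. The two homotopies are close near $L\cap F(A)$ and can be
patched. This is the required realization over $L'=Q$, and its set $K'$ is $A$. By
Lemma \ref{lem-exh}, it remains to show that $\mathcal P$ is closed under attaching
handles and caps.

\medskip\noindent
\emph{Case 1: a handle $E$.} By homotopy extension, $dF$ extends over $E$ to a bundle
map homotopic to $\iota$. We have $\dim E\leq d<n$. By (T2) and (T5), we can deform it
away from $A$ until it is the differential of a map which is $\bar\partial$-flat along
$E$ and embeds $E\setminus A$ in $X\setminus Q$. Holomorphic approximation as in (T5)
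shows that $A\cup E\in\mathcal P$.

\medskip\noindent
\emph{Case 2: a cap $B$.} Put $A'=A\cup B$ and $C=A\cap B$. A trivialization of $N$
extends the chart to coordinates $(z_1,w)\in\CC\times\CC^{n-1}$ near $B$.

\emph{Making $F$ fibre-preserving.} Choose a small convex neighbourhood
$\widetilde C$ of $C$ in $N$, whose closure is mapped off $L$. Choose an
$\holo$-convex neighbourhood $Q^+$ of $Q$ which misses
$F(\partial\widetilde C\cap\{x_1\geq-2\})$. Choose a compact convex neighbourhood $B^+$
of $B$ such that
\[
P=B^+\cap\{x_1=0\}\subset\widetilde C\cap F^{-1}((Q^+)^\circ).
\]
Rescale $h$ so that $z_1(B^+\cup\widetilde C)\Subset\Delta$.

The set $F(A)$ is $\holo$-convex, being the intersection of $Q$ with a closed
submanifold of a neighbourhood of $Q$. By the Oka--Weil theorem, so is $F(C)$. We may
therefore assume that $F$ maps a convex neighbourhood of the closure of
$\widetilde C$ onto a Runge domain. The same holds for the map to $\Delta\times Z$ which
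keeps $z_1$ and scales $w$ into a small coordinate ball of $Z$. Contracting the convex
set to a point joins these two maps by an isotopy of Runge embeddings. By (T4), after
composing $h$ with an automorphism of $X$, the map $\gamma=(hF,w)$ is as close to $\id$
on $\widetilde C$ as we wish.

Now $F_1=F\gamma^{-1}$ is a fibre-preserving map to $\Delta\times Z$. By (T3),
$\gamma\alpha=\beta$, that is, $F\alpha=F_1\beta$ on a fixed neighbourhood of $C$. We may
assume that $F\alpha(A)\subset(Q^+)^\circ$ and $\beta(B)\subset(B^+)^\circ$.

Let $D$ be the intersection of $\{\re c\geq-1\}$ with a closed disc in $\Delta$
containing $z_1(B^+)$ in its interior. By the choice of $Q^+$,
\[
Q^+\cap h^{-1}(D)=Q_1\sqcup Q_2,
\]
where $Q_1$ is the part in $F(\widetilde C)$, and both parts are compact. Their union is
$\holo$-convex, and $F_1(P)\subset Q_1^\circ$.

\emph{Claim.} For all small $\eta>0$, the map $F_1$ is a uniform limit on
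$P_\eta=B^+\cap\{|x_1|\leq\eta\}$ of fibre-preserving holomorphic embeddings
$g\colon B^+\to(\Delta\times Z)\setminus Q_2$.

Let $I$ be the segment $z_1(P)$. By convexity there is a complex affine map $s$ whose
graph over $I$ lies in $P$. Then $c\mapsto F_1(c,s(c))$ is a section over $I$ which
avoids $Q_2$. Choose $Z_0\subset Z$ as in (T2), with $Q_2\subset\Delta\times Z_0^\circ$.

As $\dim Z\geq2$, the pairs $(Z\setminus(Q_2)_c,Z\setminus Z_0)$ are $1$-connected. So
for each $c$ the value of the section can be moved to $Z\setminus Z_0$ along a path
avoiding $(Q_2)_c$, and nearby $c$ can use nearby paths. Any two such paths are
homotopic through such paths, so these local choices can be joined along $I$. Hence the
section is homotopic, through sections avoiding $Q_2$, to one with values in
$Z\setminus Z_0$, and then to a constant $b\in Z\setminus Z_0$.

Carry along frames of the fibres, and make the homotopy real analytic in $c$, keeping
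its ends. We obtain an isotopy $\phi_t$ of fibre-preserving holomorphic embeddings,
defined near the graph of $s|_I$ and avoiding $Q_2$. It goes from $F_1$ to
$g_0(c,w)=(c,\omega(w-s(c)))$, where $\omega$ parametrizes a small ball about $b$. By
(T1), the union of $Q_2$ with the image of the graph under $\phi_t$ is $\holo$-convex.
It thus has arbitrarily small $\holo$-convex neighbourhoods. By the Oka--Weil theorem
and compactness in $t$, the same holds with the graph replaced by any compact convex
set close enough to it.

Put $\delta_\mu(c,w)=(c,s(c)+\mu(w-s(c)))$. Take $\mu_0$ and $\eta$ small. On $P_\eta$,
consider the isotopy $F_1\delta_\mu$, $1\geq\mu\geq\mu_0$, followed by
$\phi_t\delta_{\mu_0}$. All its images avoid $Q_2$ and have $\holo$-convex union with
$Q_2$; in the first part this holds because they are images of convex sets and lie in
$Q_1$. The final map $g_0\delta_{\mu_0}$ is defined on all of $B^+$ and avoids
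$\Delta\times Z_0$. Apply (T4) to the reversed isotopy, extended by $\id$ near $Q_2$. We
get a fibre-preserving automorphism $\Phi$, close to $\id$ near $Q_2$, such that
$g=\Phi g_0\delta_{\mu_0}$ is close to $F_1$ on $P_\eta$. This proves the claim.

\emph{Gluing.} Fix a small $\eta$, and put
\[
A_1=A'\setminus(B\cap\{x_1\beta>\eta/2\}),\qquad B_1=B\cap\{x_1\beta\geq-\eta/2\}.
\]
The maps $F\alpha$ and $g\beta$ are arbitrarily close on a fixed neighbourhood of
$A_1\cap B_1$. By (T3), after precomposition with maps close to $\id$, they glue to a
locally biholomorphic map $F'$ near $A'$. It is injective on $A_1$ and on $B_1$.

The set $F'(B_1\setminus A_1)$ lies in $g(B^+\cap\{x_1\geq0\})$, which meets $Q^+$ only
within $Q_1\cap\{\re h\geq0\}$. On the other hand, the compact set
$L\cup F\alpha(\overline{A_1\setminus B_1})$ lies in $(Q^+)^\circ$. It misses
$Q_1\cap\{\re h\geq0\}$, because $hF\alpha=z_1\beta$ near $C$. Neither this compact set
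nor $Q_1$ depends on $g$. So for close approximation $F'$ is injective on $A'$, and
$F'(A'\setminus A_0^\circ)$ misses $L$. Collapsing the cap extends the homotopy. Thus
$A'\in\mathcal P$.
\end{proof}

\begin{proposition}\label{prop-limit}
The embedding associated with a realization over $L$, possibly empty, is a uniform
limit on $K$ of proper holomorphic embeddings $\Omega\to X$ homotopic to $q|_\Omega$,
where the sets $\Omega\supset K$ are Runge open in $S$. If $X$ satisfies {\rm(F)}, one
can take $\Omega=S$.
\end{proposition}

\begin{proof}
Start with the given realization. By Remark \ref{rem-hull} and Proposition
\ref{prop-target}, we find realizations $(G_j,H_j)$ over sets
$L_j\subset L_{j+1}^\circ$ exhausting $X$, each approximating its predecessor over a
neighbourhood of the preceding set. Under (F) we insert Proposition \ref{prop-source}
at each step, so that the sets $K_j$ exhaust $S$. Let $f_j$ be the associated
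embeddings.

The map $G_j$ is a homeomorphism near $L_j\cap\Sigma_j$. By a degree argument,
$G_{j+1}$ takes each value $y\in S$ near $K_j$ at a point close to $f_j(y)$. Hence
$K_j\subset K_{j+1}^\circ$, and $f_{j+1}$ is as close as we wish to $f_j$ on a fixed
neighbourhood of $K_j$. The closed subset $S\setminus K_j^\circ$ of $W$ misses
$G_j(L_{j-1})$. So it also misses $G_{j+1}(L_{j-1})$, which means that
\[
f_{j+1}(K_{j+1}\setminus K_j^\circ)\cap L_{j-1}=\emptyset.
\]
If the approximations are close enough, the $f_j$ converge on $\Omega=\bigcup K_j$ to an
injective holomorphic immersion which also satisfies all these conditions. It is
therefore proper. The homotopies from $f_j$ to $q|_{K_j}$ induced by $H_j$ converge as
well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Give $N=\operatorname{coker}\vartheta$ a holomorphic structure by Grauert's Oka
principle. Let $\overline N$ be its fibrewise compactification to a bundle of closed
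balls. The nowhere vanishing section gives a section $\nu$ of $\partial\overline N$.
Form $W$ from $\overline N$, $S\times[0,1]$ and $X$ by identifying $(y,0)$ with $\nu(y)$
and $(y,1)$ with $f(y)$. The natural retraction $q\colon W\to X$ is a homotopy
equivalence with $q|_S=f$. A splitting $f^*TX\cong TS\oplus N$ gives $\iota$.

By Grauert's Oka principle and the holomorphic tubular neighbourhood theorem, $f$
extends from a neighbourhood of $R$ in $S$ to an injective holomorphic map $F$ near $R$
in $N$, with $dF$ homotopic to $\iota$. By Lemma \ref{lem-convex}(2) with $L=\emptyset$,
we may assume that $F(R)$ is $\holo$-convex. Then $F^{-1}$ is a realization over $F(R)$
with $K=R$, and Proposition \ref{prop-limit} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-oka}]
The condition is clearly necessary. Conversely, give $N$ a holomorphic structure and
identify it with a tubular neighbourhood of $g(S)$. With $W=X$ and $q=\id$ we obtain a
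formal embedding. Apply Proposition \ref{prop-limit} with $L=\emptyset$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Necessity in (1) is due to Forster \cite{Fo67}. For the other assertions, Theorem
\ref{thm-main} requires only an injective homomorphism $TS\oplus\CC\to f^*TX$. In (1) it
is given by a trivialization of $TS$. In (2) it is a section of a bundle whose fibre is
$2(n-d-1)$-connected. Such a section exists, because $S$ has the homotopy type of a
complex of dimension at most $d$, and $d\leq2(n-d)-1$.
\end{proof}

\section{Open problems}

The fibration in (F) was used only to attach a cap in Proposition \ref{prop-source}.

\begin{problem}
Does Theorem \ref{thm-oka} hold for every Stein manifold of dimension at least three
with the density property, or at least for those with the algebraic overshear density
property?
\end{problem}

For $X=\CC^2$ all the other steps remain valid. In that step, however, the fibre is
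$\CC$, and (T4) fails.

\begin{problem}
Does Proposition \ref{prop-source} hold for $X=\CC^2$? If so, every open Riemann
surface embeds properly in $\CC^2$.
\end{problem}

\end{document}
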